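\documentclass[reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]

\newcommand{\ii}{\mathsf{i}}
\newcommand{\ee}{\mathsf{e}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\Sy}{\mathcal{S}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ep}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Euler--Poisson: two fluids in the plane]{Global Smooth Two-Fluid Dynamics in the Two-Dimensional Euler--Poisson System}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The full Euler--Poisson system couples two compressible fluids, ions and electrons, through their electric field. In two space dimensions, small global smooth flows were known only for its one-fluid reductions. We prove that small, localized, neutral and irrotational perturbations of the constant state are global and scatter, for all masses and temperatures for which the two sound speeds differ. When the speeds coincide, arbitrarily small data can blow up.
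\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Formulation}

\subsection{The two-fluid Euler--Poisson system}

An unmagnetized plasma of isothermal ions ($a=\ii$) and electrons ($a=\ee$) obeys
\begin{equation}\label{EP}
\begin{split}
\partial_t n_a+\dv(n_av_a)&=0,\\
m_an_a(\partial_tv_a+v_a\cdot\nabla v_a)+T_a\nabla n_a&=-e_an_a\nabla\phi,\\
-\Delta\phi&=n_\ii-n_\ee .
\end{split}
\end{equation}
The masses $m_a$ and temperatures $T_a$ are positive, the charges are $e_\ii=-e_\ee=1$, and the sound speeds are $c_a=\sqrt{T_a/m_a}$. There is no dissipation. For a neutral gas, arbitrarily small smooth perturbations of a constant state can blow up (Sideris \cite{Sid}, Rammaha \cite{Ram}). The basic question about \eqref{EP} is whether the dispersion created by the electric field prevents this.

In $\mathbb R^3$, Guo \cite{Guo} showed that it does when the ions are frozen, and Guo and Pausader \cite{GP} showed the same when the electrons are massless. The latter paper asks whether small shocks are absent for the full system. Guo, Ionescu and Pausader \cite{GIP} proved this in $\mathbb R^3$, for a small mass ratio and a range of temperature ratios, and also treated the Euler--Maxwell system. These proofs rely on pointwise decay that is integrable in time. Such decay fails in $\mathbb R^2$, even for linear waves.

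Here we answer the question in $\mathbb R^2$, for all values of the parameters. Write
\[
n_a=1+\rho_a,\qquad U=(\rho_\ii,\rho_\ee,v_\ii,v_\ee,\nabla\phi).
\]
Let $\Omega=x_1\partial_2-x_2\partial_1$ and $\Gamma=(\partial_1,\partial_2,\Omega)$, and set
\[
\|U\|_{H^N_\Gamma}=\sum_{|\beta|\le N}\|\Gamma^\beta U\|_{L^2(\mathbb R^2)},\qquad
\|U\|_Y=\sum_{|\beta|\le N}\|\jb x^{3/4}\Gamma^\beta U\|_{L^2(\mathbb R^2)} .
\]
The $Y$ norm is finite for all $\rho_a,v_a\in C_c^\infty$ with $\int(\rho_\ii-\rho_\ee)=0$. In the plane this neutrality is necessary for the energy to be finite.

\begin{theorem}\label{Main}
\emph{(i)} Assume $c_\ii\ne c_\ee$. There are $N$ and $\bar\ep>0$ such that every initial datum with $\operatorname{curl}v_a(0)=0$ and $\|U(0)\|_Y=\ep\le\bar\ep$ generates a unique global solution $U\in C([0,\infty);H^N_\Gamma)$ of \eqref{EP}. It satisfies
\[
\sup_{t\ge0}\|U(t)\|_{H^{N-1}_\Gamma}+\|(\rho,v)\|_{L^2([0,\infty);W^{1,\infty})}\lesssim\ep .
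\]
Moreover there is a solution $U_{\rm lin}$ of the linearized system such that
\[
\|U(t)-U_{\rm lin}(t)\|_{H^{N-1}_\Gamma}+\|(\rho,v)(t)\|_{W^{1,\infty}}\to0\qquad\text{as }t\to\infty .
\]

\emph{(ii)} Assume $c_\ii=c_\ee$. For every $N$ there are irrotational data in $C_c^\infty$, arbitrarily small in $Y$, whose smooth solution is not global.
\end{theorem}

Part (i) is the main result. We do not compute $N$, and the rate of convergence we obtain is only a negative power of $\log t$. Part (ii) reduces to the classical blow-up of a neutral gas and shows that the hypothesis of (i) is sharp.

To our knowledge, the earlier two-dimensional results of this kind all concern a single fluid. Ionescu and Pausader \cite{IP} and Li and Wu \cite{LW} treated the electron equation; see Guo, Han and Zhang \cite{GHZ} for dimension one. For recent work on the ion equation, including the planar case, see Ertzbischoff, Jurja and Widmayer \cite{EJW} and their references. These models have no quadratic resonances at nonzero frequencies. The closest work is that of Deng, Ionescu and Pausader \cite{DIP} on the planar Euler--Maxwell system for electrons, which is a resonant system of two Klein--Gordon equations. Zhu \cite{Zhu} studied semilinear systems of that type.

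\subsection{Presentation of the paper}

The linearization of \eqref{EP} has a Langmuir branch $p_\ee$, of Klein--Gordon type, and an acoustic branch $p_\ii$. The latter vanishes at the origin and has an inflection point, so ion waves decay no faster than $t^{-5/6}$. The interactions $\ee\leftrightarrow\ee+\ii$ and $\ee\leftrightarrow\ii+\ii$ are resonant on hypersurfaces. The method of \cite{DIP} uses decay at almost the rate $t^{-1}$, and it uses that the resonant terms in the energy estimate gain a derivative. Neither holds here.

We deal with the slow decay by asking for very little. We propagate only that the profile of the solution varies by $O(j^{-K})$ on the time interval $t\simeq2^j$. On that interval the solution is then a well-localized free wave, emitted at a time $2^{\theta j}$ with $\theta\ll1$, plus a remainder of size $j^{1-K}$. Theorem \ref{Tri} shows that any quadratic interaction costs only $j^C$ if one factor has angular regularity, and gains $2^{-\delta j}$ if that factor is a localized free wave. The argument closes because
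\[
2^{-\delta j}+j^{C}j^{2-2K}\lesssim j^{-K}\qquad\text{for large }K.
\]
We never need to locate or separate the space-time resonances. This is why all parameters can be treated.

The second difficulty is the resonance between an ion wave and an electron wave of very high frequency, for which the loss of derivatives rules out semilinear estimates. We measure the solution by its wave action instead of its energy. This interaction conserves the action (the Manley--Rowe relation), so only a commutator is left. High-frequency electron waves are supersonic, so the resonance is never collinear. The commutator therefore splits into a part removed by a normal form and a null form. The null form gains a factor $\jb x^{-1}$, which we exploit by a Morawetz estimate for the nonlinear flow.

Several tools are borrowed. Normal forms and null forms go back to Shatah \cite{Sha} and Klainerman \cite{Kla}, and were combined by Kosecki \cite{Kos}. The use of many rotation vector fields, and of an oscillatory integral bound in the energy estimate, follows \cite{DIP}. We use functions of bounded quadratic variation as in Hadac, Herr and Koch \cite{HHK}, and a spherically averaged Strichartz estimate in the spirit of \cite{Tao,GLNW}. Theorem \ref{Tri}(a) is related to the convolution estimates of \cite{BHHT,HKO}. Lemma \ref{Osc} adapts an argument for trilinear oscillatory integrals from \cite{CLTT,Li}.

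Section \ref{SecLin} contains the linear estimates and Section \ref{SecNF} the algebraic structure. The trilinear estimates are proved in Section \ref{SecTri}. Section \ref{SecL2} controls the highest derivatives, and Section \ref{SecEnd} completes the proof.

\subsection{Notations and preliminary results}

The two species play symmetric roles, so in part (i) we assume $c_\ii<c_\ee$. We fix a large integer $K$ and put $N=2K$. \emph{Exponents} written $C,C_0,C_1$, and the constants $C_*,\delta,\gamma$, do not depend on $K$. Implicit constants may depend on $K$. We write $u^+=u$ and $u^-=\bar u$.

Let $\varphi$ be even and smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put $P_{\le\lambda}=\varphi(|\nabla|/\lambda)$ and $P_\lambda=P_{\le\lambda}-P_{\le\lambda/2}$ for $\lambda\in2^{\mathbb Z}$. The eigenvalues $\ell$ of $-i\Omega$ are called angular frequencies, and $\max(|\xi|,|\ell|)$ is the joint frequency. For dyadic $M\ge1$ put
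\[
S_{\le M}=P_{\le M}\,\varphi(-i\Omega/M),\qquad S_M=S_{\le M}-S_{\le M/2}\quad(S_1=S_{\le1}),
\]
and $\tilde S_M=\sum_{M/8\le M'\le8M}S_{M'}$. These operators are averages of translations and rotations against measures of bounded mass. We use the norms
\[
\|f\|_{\mathcal A}=\sum_MM^{K/4}\|S_Mf\|_{L^\infty},\qquad \|f\|_{\mathcal B}=\sup_MM^N\|S_Mf\|_{H^{-1/2}} .
\]
Write $fg=\sum_M(S_Mf\,S_{\le M}g+S_{<M}f\,S_Mg)$. Since multiplication by a $W^{1,\infty}$ function is bounded on $H^{-1/2}$, this gives
\begin{equation}\label{prod}
\|fg\|_{\mathcal A}\lesssim\|f\|_{\mathcal A}\|g\|_{\mathcal A},\qquad
\|fg\|_{\mathcal B}\lesssim\|f\|_{\mathcal A}\|g\|_{\mathcal B}+\|f\|_{\mathcal B}\|g\|_{\mathcal A}.
\end{equation}

Bilinear operators are written
\[
T_\fm(V,w)=\iint e^{ix\cdot(\xi+\eta)}\fm(\eta,\xi)\hat V(\eta)\hat w(\xi)\,d\eta\,d\xi .
\]

\begin{lemma}\label{Null}
Let $\fm$ be supported in $|\eta|\simeq\lambda$, $|\xi|\simeq\Lambda$, with $|\partial_\eta^\beta\partial_\xi^{\beta'}\fm|\le\lambda^{-|\beta|}\Lambda^{-|\beta'|}$ for $|\beta|+|\beta'|\le10$. Let $V$ and $w$ have joint frequencies $\lesssim R$ and $\lesssim M$, where $R,M\ge1$. Then
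\[
\|\jb x\,T_{(\eta\wedge\xi)\fm}(V,w)\|_{L^2}\lesssim(R\Lambda+M\lambda)\|V\|_{L^\infty}\|w\|_{L^2}.
\]
\end{lemma}

\begin{proof}
We may localize $V$ and $w$ to frequencies $\simeq\lambda$ and $\simeq\Lambda$. The operator is the integral of $\nabla V(\cdot-y)\wedge\nabla w(\cdot-y')$ against a kernel that is integrable with the weight $1+\lambda|y|+\Lambda|y'|$. Now use
\[
\jb x|\nabla f\wedge\nabla g|\lesssim|\Gamma f||\nabla g|+|\nabla f||\Gamma g|,
\]
together with $\|\Gamma(V(\cdot-y))\|_{L^\infty}\lesssim(R+\lambda|y|)\|V\|_{L^\infty}$ and its analogue for $w$.
\end{proof}

Our dispersion relations are semialgebraic, and we use the following standard facts \cite{BCR}. Sets defined from semialgebraic ones by first-order formulas are semialgebraic. The members of a semialgebraic family have bounded complexity, and in particular boundedly many components. A positive semialgebraic function of $A$ exceeds $A^{-C}$ for large $A$.

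\begin{lemma}\label{Sub}
Let $\mathcal K_A$, $A\ge2$, be an increasing semialgebraic family of compact sets of pairs $(y,\pi)\in\mathbb R^d\times\mathbb R^{d'}$ with $|y|\lesssim A$. Let $F$ be semialgebraic and continuous on each $\mathcal K_A$, and suppose that no $F(\cdot,\pi)$ vanishes on a nonempty open set. Then for each $J$ there is $C$ such that
\[
\sup_\pi\big|\{y:\ (y,\pi)\in\mathcal K_A,\ |F(y,\pi)|\le A^{-C}\}\big|\lesssim A^{-J}.
\]
\end{lemma}

\begin{proof}
Let $\epsilon(A)$ be the supremum of those $\epsilon\le1$ for which no set $\{y:(y,\pi)\in\mathcal K_A,\ |F|\le\epsilon\}$ contains a cube of side $s=A^{-J-d}$. It is positive by compactness. It is also nonincreasing and semialgebraic, so $\epsilon(A)>A^{-C}$. In a grid of mesh $s$, every cube that meets the set in the statement therefore meets its boundary. This boundary lies in an algebraic hypersurface of bounded degree, so there are $O((A/s)^{d-1})$ such cubes.
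\end{proof}

\section{Linear Decay}\label{SecLin}

\subsection{The dispersion relations}

Let $\mathbf m=\operatorname{diag}(\sqrt{m_a})$, $\mathbf c=\operatorname{diag}(c_a)$, and let $\mathbf k$ be the vector with entries $k_a=e_a/\sqrt{m_a}$. The linearized equation for $\rho=(\rho_\ii,\rho_\ee)$ is $(\partial_t^2+L^2)\mathbf m\rho=0$, where $L=L(|\nabla|)\ge0$ and
\[
L(r)^2=r^2\mathbf c^2+\mathbf k\mathbf k^T .
\]
Let $p_\ii<p_\ee$ be the eigenvalues of $L(r)$, and put $q_a=p_a/r$.

\begin{lemma}\label{Disp}
The functions $p_\ii$ and $p_\ee$ are semialgebraic and extend to an odd and an even analytic function on $\mathbb R$, respectively. Near infinity they have convergent expansions $p_a=c_ar+k_a^2/(2c_ar)+O(r^{-3})$. The unit eigenvectors are analytic in $r^2\in[0,\infty]$ and tend to the standard basis at infinity. Moreover, for some $c_0<c_\ee$,
\begin{gather*}
p_\ii\simeq r,\qquad p_\ee\simeq\jb r,\qquad p_a'\simeq r/p_a,\qquad p_a-c_ar\simeq p_a\jb r^{-2},\\
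p_\ii'\le q_\ii\le c_0,\qquad -q_\ii'\simeq r\jb r^{-4},\qquad p_\ee'<c_\ee,\qquad p_\ee''\gtrsim\jb r^{-3}.
\end{gather*}
\end{lemma}

\begin{proof}
The characteristic equation is
\[
\frac{k_\ii^2}{q^2-c_\ii^2}+\frac{k_\ee^2}{q^2-c_\ee^2}=r^2 .
\]
Its left side has negative derivative on $(c_\ii,c_\ee)$ and on $(c_\ee,\infty)$. Thus $q_\ii$ is analytic in $r^2\ge0$ and decreases from some $c_0<c_\ee$ to $c_\ii$, with $q_\ii-c_\ii\simeq\jb r^{-2}$ and $-q_\ii'\simeq r\jb r^{-4}$. Also $q_\ee^2-c_\ee^2\simeq r^{-2}$.

The eigenvalues of $L^2$ are simple for $r\ge0$, and those of $r^{-2}L^2$ are simple at $r=\infty$. Perturbation theory gives the analyticity, the expansions, and $p_ap_a'=r|\mathbf c\,\mathbf e|^2$, where $\mathbf e$ is the unit eigenvector. For $a=\ee$ we have $p_\ee(s)^2\ge s^2|\mathbf c\,\mathbf e|^2+(\mathbf k\cdot\mathbf e)^2$, with equality at $s=r$. Hence $p_\ee''\ge|\mathbf c\,\mathbf e|^2(\mathbf k\cdot\mathbf e)^2p_\ee^{-3}$, and $(\mathbf k\cdot\mathbf e)^2\ge p_\ee^2-c_\ee^2r^2\gtrsim1$. Convexity gives $p_\ee'<c_\ee$.
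\end{proof}

\subsection{Space-time estimates}

Let $I$ be a time interval of length at most $T$, with $T\ge2$. A scalar function $u$ \emph{of type} $(\iota,a)$, where $\iota=\pm$, has profile $f=e^{it\iota p_a}u$. A $\mathbb C^2$-valued function has profile $f=e^{itL}u$. Put
\begin{gather*}
[u]_I=\sup_{t_0<t_1<\dots\in I}\Big(\sum_k\|f(t_{k+1})-f(t_k)\|_{L^2}^2\Big)^{1/2},\\
\|u\|_I=\sup_I\|u\|_{L^2}+[u]_I,\qquad \|u\|_*=\sup_I\|u\|_{L^2}+\|\partial_tf\|_{L^2(I;L^2)} .
\end{gather*}
Testing against functions whose profile is a step function gives
\begin{equation}\label{dual}
[u]_I\lesssim\sup_{\|y\|_I\le1}\Big|\int_I\jb{(\partial_t+iL)u,y}\,dt\Big| .
\end{equation}

Extend $f$ by zero and let $\tilde f(\tau)$ be its Fourier transform in time. Given $\mu\le1$, write $u=u^<+u^>$, where the profile of $u^<$ has transform $\varphi(\tau/\mu)\tilde f$. The $L^2L^2$ norm of $f(\cdot+s)-f$ is $O(|s|^{1/2}\|u\|_I)$, and also $O((|s|+|s|^{1/2})\|u\|_*)$. Therefore
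\begin{equation}\label{mod}
\begin{gathered}
\|u^>\|_{L^2L^2}\lesssim\min\big(\mu^{-1/2}\|u\|_I,\ \mu^{-1}\|u\|_*\big),\\
\int_{|\tau|\le2}\|\tilde f(\tau)\|_{L^2}\,d\tau\lesssim\log T\,\|u\|_I .
\end{gathered}
\end{equation}
The second line follows from the first by Cauchy--Schwarz on dyadic ranges of $|\tau|\ge1/T$.

\begin{lemma}\label{Str}
If $u$ has type $(\iota,a)$ and frequency $\simeq\lambda$, then
\begin{align}
\|u\|_{L^2_tL^\infty_rL^2_\theta}&\lesssim(\log T)^2\jb\lambda^2p_a(\lambda)^{1/2}\|u\|_I,\label{str}\\
\|\jb x^{-1/2}u\|_{L^2L^2}&\lesssim(\log T)^2p_a'(\lambda)^{-1/2}\|u\|_I.\label{le}
\end{align}
The same bounds hold for $u^<$ on the whole time axis. If the angular frequencies of $u$ are $\lesssim R$, then the left side of \eqref{str} controls $R^{-1/2}\|u\|_{L^2L^\infty}$.
\end{lemma}

\begin{proof}
The profile of $u^<$ is an average of time translates of $f$, and the last assertion is Bernstein's inequality on the circle. So we only need to prove \eqref{str} and \eqref{le}. By \eqref{mod} with $\mu=1$, and Bernstein's inequality for $u^>$, it suffices to treat a free wave of norm one, with a single factor $\log T$.

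For \eqref{str} we may take a single angular mode, with Fourier transform $k^{-1/2}g(k)e^{i\ell\arg\xi}$, $k=|\xi|$. Then
\[
|u(t,x)|\lesssim\int_0^{2\pi}|G(t,|x|\sin\theta)|\,d\theta,\qquad G(t,y)=\int e^{i(yk-t\iota p_a(k))}g(k)k^{1/2}dk .
\]
Plancherel's theorem in $t$ gives $\|G(\cdot,y)\|_{L^2}^2\lesssim\lambda/p_a'(\lambda)\simeq p_a(\lambda)$. Also $\|G(t)\|^2_{L^2}\lesssim\lambda$, $|G|\lesssim\lambda$ and $|\partial_yG|\lesssim\lambda^2$. Separate the set $|\cos\theta|\le1/T$ and use Cauchy--Schwarz on its complement. With $r=|x|$ we get
\[
|u|^2\lesssim T^{-2}\lambda^2+\frac{\log T}{r}\int_{-r}^r|G(t,y)|^2dy .
\]
The average of $|G|^2$ is $O(\lambda/T)$ if $r\ge T$, and $O(|G(t,0)|^2+T^{-2}\lambda^4)$ if $r\le1/T$. Summing over the $O(\log T)$ remaining dyadic values of $r$ and integrating in $t$ gives \eqref{str}.

For \eqref{le}, localize to a frequency sector where, say, $|\partial_1p_a|\gtrsim p_a'(\lambda)$. Plancherel's theorem in $(t,x_2)$ gives $\iint_{|x|\le s}|u|^2\lesssim s/p_a'(\lambda)$. Sum over dyadic $1\le s\le T$, and use conservation of the $L^2$ norm for $|x|\ge T$.
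\end{proof}

\begin{lemma}\label{Mult}
Let $\zeta$ be real with $|\zeta|+\jb x|\nabla\zeta|\lesssim1$, and let $u,u'$ have frequency $\simeq\Lambda\gtrsim1$. Then, for $0\le s\le1$,
\[
|\jb{[p_a,\zeta]u,u'}|\lesssim\|\jb x^{-s}u\|_{L^2}\|\jb x^{s-1}u'\|_{L^2},\qquad \|P_\Lambda(\zeta u)\|_I\lesssim(\log T)^4\|u\|_I .
\]
\end{lemma}

\begin{proof}
In the first bound $p_a$ may be truncated to $|\xi|\simeq\Lambda$. Its kernel is then $O(\Lambda^3\jb{\Lambda y}^{-10})$, and the bound follows. For the second, let $Z(t)=e^{it\iota p_a}P_\Lambda\zeta e^{-it\iota p_a}$. The increments of the profile $Zf$ are
\[
Z(t_{k+1})\big(f(t_{k+1})-f(t_k)\big)+\int_{t_k}^{t_{k+1}}Z'(t)f(t_k)\,dt .
\]
The first terms are square summable. Pair the second with functions $g_k$ such that $\sum\|g_k\|_{L^2}^2\le1$. Then apply the first bound with $s=1/2$, and \eqref{le}, to the step profiles with values $f(t_k)$ and $g_k$.
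\end{proof}

\section{The dispersive unknown}\label{SecNF}

Write $v_a=\nabla\psi_a$. Products of $\rho$, $v$, $n$ are taken species by species. Put $\Pi=1-P_{\le1}$, $h=\ln n-\rho$, $E=|\nabla|^{-1}L^{1/2}$, and
\begin{equation}\label{defz}
\varrho=\rho+\Pi h,\qquad z=E\mathbf m\varrho+iE^{-1}\mathbf m\psi .
\end{equation}
Thus $\varrho$ is $\rho$ at low frequencies and $\ln n$ at high frequencies, and $\|z\|_{L^2}^2$ is essentially the wave action. Conversely, $\varrho=\varrho[z]$ and $v=v[z]$, where
\[
\varrho[z]=\mathbf m^{-1}E^{-1}\re z,\qquad v[z]=\mathbf m^{-1}\nabla E\im z .
\]
We denote by $z_a$ the component of $z$ along the eigenvector of $p_a$, whereas $\rho_a$ and $v_a$ still refer to the species. With $\mathbf w=\mathbf c^2-|\nabla|^{-2}\Pi L^2$, the system \eqref{EP} becomes
\begin{equation}\label{eqz}
\begin{split}
(\partial_t+iL)z&=-E\mathbf m\big[P_{\le1}\dv(\rho v)+\Pi(v\cdot\nabla\ln n)\big]-iE^{-1}\big[\tfrac12\mathbf m|v|^2+\mathbf w\mathbf m h\big]\\
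&=Q(z,z)+\mathcal C .
\end{split}
\end{equation}
Here $Q$ is the symmetric real-bilinear map obtained by replacing $\rho$ and $\ln n$ by $\varrho$, and $h$ by $-\varrho^2/2$. The remainder is
\begin{equation}\label{defC}
\mathcal C=E\mathbf m\big[P_{\le1}\dv(v\,\Pi h)-\Pi(v\cdot\nabla P_{\le1}h)\big]-iE^{-1}\mathbf w\mathbf m\big(h+\tfrac12\varrho^2\big).
\end{equation}
Note that $\mathbf w$ has order $-2$, that $Q$ commutes with rotations, and that $|\nabla|L^{-1}$ is bounded. It follows that $\jb{Q(z^1,z^2),z^3}$ is a finite sum of terms
\begin{equation}\label{fact}
\int\prod_{n=1}^3\big(p_{a_n}^{1/2}u_n\big)\,dx .
\end{equation}
Here $u_n$ is obtained from $(z^n_{a_n})^\pm$ by a multiplier $\varkappa(|\xi|)e^{i\ell\arg\xi}$ with $|\ell|\le1$ and $|\varkappa^{(k)}(r)|\lesssim\jb r r^{-k}$.

Fix a large constant $C_*$ and let $\Pi_R=1-P_{\le C_*R}$. We isolate the interactions with high frequencies by writing
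\begin{equation}\label{split}
\begin{gathered}
Q(z,z)=\sum_RQ\big(S_Rz,(S_R+2S_{>R})z\big)=\sum_R\HH_Rz+\mathcal R,\\
\HH_Rw=2\Pi_RQ(S_Rz,\Pi_Rw).
\end{gathered}
\end{equation}
In the $R$-th term of $\mathcal R$, all spatial frequencies are $\lesssim R$. In the $R$-th term of $S_M\mathcal R$, the second input has joint frequency $\gtrsim M$.

A \emph{pump} at level $R$ is a single angular mode $V$ of $(p_a^{-1/2}P_\lambda S_Rz_a)^\iota$. Given a pump, let $\Sy^d$ be the class of symbols supported in $|\eta|\simeq\lambda$, $|\xi|\ge C_*R/2$, and satisfying
\[
|\partial_\eta^\beta\partial_\xi^{\beta'}\fm|\lesssim R^C\lambda^{-|\beta|}|\xi|^{d-|\beta'|}
\]
up to a fixed large order, independent of $K$. For such $\fm$, the map $T_\fm(V,\cdot)$ is a pseudodifferential operator of order $d$ with seminorms $O(R^C\|V\|_{L^\infty})$.

The component $(\HH_Rw)_{b'}$ is a sum, over pumps and over $b,\iota'$, of terms $T_\fm(V,w_b^{\iota'})$. Such a term has the phase
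\[
\Phi=\iota p_a(|\eta|)+\iota'p_b(|\xi|)-p_{b'}(|\xi+\eta|).
\]
We call the term \emph{diagonal} if $\iota'=+$ and $b=b'$. We call $\fm$ \emph{divisible} if $\fm=\Phi\fn$, with $\fn\in\Sy^0$ in the diagonal case and $\fn\in\Sy^{-1}$ otherwise.

\begin{lemma}\label{Alg}
\emph{(i)} The symbols of $(\HH_Rw)_{b'}+\Pi_R\big(v_{b'}[S_Rz]\cdot\nabla\Pi_Rw_{b'}\big)$ lie in $p_a(\lambda)\Sy^0$.

\emph{(ii)} Every $\fm\in p_a(\lambda)\Sy^0$ is the sum of a divisible symbol and a symbol $(\eta\wedge\xi)\fn'$ with $\fn'\in\Sy^{-1}$. The second is absent for nondiagonal terms.

\emph{(iii)} $\re\jb{\HH_Rw,w}$ is a sum of terms $\re\jb{T_\fm(V,w_b^{\iota'}),w_{b'}}$ with divisible symbols.
\end{lemma}

\begin{proof}
(i) The maps from $V$ to $\varrho$ and $v$ have symbols of size at most $p_a(\lambda)$. With $v=v[S_Rz]$, the only terms of positive order in $w$ are
\[
-E(v\cdot\nabla)E^{-1}\re w-iE^{-1}(v\cdot\nabla)E\im w .
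\]
The matrix $v\cdot\nabla$ is diagonal and $E=|\xi|^{-1/2}\mathbf c^{1/2}(1+O(|\xi|^{-2}))$. So this expression equals $-v\cdot\nabla w$ up to order zero. The eigenvectors differ from the standard basis by $O(|\xi|^{-2})$.

(ii) For nondiagonal terms $|\Phi|\gtrsim|\xi|$, because $c_\ii\ne c_\ee$. For diagonal terms $\Phi$ obeys the bounds of $p_a(\lambda)\Sy^0$. Unless $(a,b)=(\ii,\ee)$, we have $c_b\le c_a$. Since $p_b'<c_b$ at high frequency, this gives
\[
|\Phi|\ge p_a(|\eta|)-c_a|\eta|\gtrsim p_a(\lambda)R^{-2}.
\]
If $(a,b)=(\ii,\ee)$, then $c_0<c_\ee$ gives $|\Phi|\gtrsim\lambda$ where $|\eta\wedge\xi|\ll|\eta||\xi|$. We divide by $\Phi$ there and by $\eta\wedge\xi$ elsewhere.

(iii) Let $Q^0$ be defined like $Q$, with $\Pi$ replaced by $0$ and $P_{\le1}$ by $1$. Integration by parts gives $\re\jb{2Q^0(u,w),y}=H(u,w,iy)$, where
\[
H(z^1,z^2,z^3)=\sum_am_a\int\big(\varrho^1v^2\cdot v^3+\varrho^2v^1\cdot v^3+\varrho^3v^1\cdot v^2-c_a^2\varrho^1\varrho^2\varrho^3\big)\,dx ,
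\]
with $\varrho^n=\varrho_a[z^n]$ and $v^n=v_a[z^n]$. The form $H$ is symmetric. The complex-linear part $\Xi$ of $2Q^0(u,\cdot)$ therefore satisfies
\[
2\re\jb{\Xi w,w}=H(u,w,iw)-H(u,iw,w)=0 .
\]
Applying this on each branch, we see that the diagonal terms of $Q^0$ contribute nothing. Next, with $G(z,z)=-\frac12E\mathbf m\Pi(\varrho[z]^2)$, formula \eqref{eqz} gives
\[
Q(z,z)-Q^0(z,z)=iLG(z,z)-2G(iLz,z).
\]
So the symbols of $Q-Q^0$ are $-i\Phi$ times those of $G$, which lie in $\Sy^0$. The nondiagonal terms of $Q$ are divisible by (i) and (ii).
\end{proof}

\section{Trilinear Theorem}\label{SecTri}

\subsection{Statement}

We call a free wave $V=e^{-itL}f$ \emph{$A$-regular} if $\hat f$ is supported in $|\xi|\ge1/A$, $|\hat f|\le A$, and $\|V(t)\|_{L^\infty}\le A/|t|$ for all $t\neq0$.

\begin{theorem}\label{Tri}
There are $C_0$ and $\delta>0$ with the following property. Let $|I|\le T$ and $A\gtrsim\log T$. Let $V$ have joint frequency $\lesssim A$, and let $w,y$ have spatial frequency $\lesssim A$. Put $\TT=\int_I\jb{Q(V,w),y}\,dt$.

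\emph{(a)} In all cases, $|\TT|\lesssim A^{C_0}\|V\|_I\|w\|_I\|y\|_I$.

\emph{(b)} If $I\subset[T/2,2T]$, $A=T^\delta$ and $V$ is $A$-regular, then $|\TT|\lesssim T^{-\delta}\|w\|_I\|y\|_I$.

\emph{(c)} If for some $R\ge1$ the spatial frequency of $V$ is at most $2R$, and those of $w,y$ are at least $C_*R$, then
\[
|\TT|\lesssim\|V\|_I\big(\|w\|_I+A^{C_0}\|w\|_*\big)\|y\|_I .
\]
\end{theorem}

No angular regularity is required of $w$ or $y$. In the proof we may assume that $A$ is large.

\subsection{Phase analysis}

Let $\xi_1+\xi_2+\xi_3=0$ and $r_n=|\xi_n|\lesssim A$. In this section
\[
\Phi=\sum_n\iota_np_{a_n}(r_n),\qquad\kappa=\prod_np_{a_n}(r_n),\qquad D_n=r_1+r_2+r_3-2r_n\ge0 .
\]
Integrals in $r=(r_1,r_2,r_3)$ are over the set where all $D_n\ge0$. Heron's formula gives
\begin{equation}\label{heron}
|\xi_1\wedge\xi_2|^2\simeq r_1r_2r_3\min_nD_n,\qquad\min_nD_n\le\min_nr_n .
\end{equation}
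Let $\hat f_n=|\xi|^{-1/2}g_n(|\xi|)e^{i\ell_n\arg\xi}$. The integral of $\fm(r)\prod\hat f_n(\xi_n)$ over $\xi_1+\xi_2+\xi_3=0$ vanishes unless $\sum\ell_n=0$. In that case it equals
\begin{equation}\label{polar}
4\pi\int\fm(r)\,\frac{(r_1r_2r_3)^{1/2}}{|\xi_1\wedge\xi_2|}\cos(\ell_1\Theta'+\ell_2\Theta)\prod_ng_n(r_n)\,dr .
\end{equation}
Here $\Theta'$ and $\Theta$ are the angles from $\xi_3$ to $\xi_1$ and to $\xi_2$, for one orientation of the triangle. By \eqref{heron}, the weight in \eqref{polar} is $\lesssim\sum_nD_n^{-1/2}$. If $|\ell_1|\lesssim A$, then summing over all angular modes costs only a factor $A$, by Cauchy--Schwarz in $\ell_2$.

Let $D$ be one of $D_1,D_2,D_3$. Let $J_n$ be the absolute value of the Jacobian of $(\Phi,D)$ in the two variables other than $r_n$. Since $\partial_nD=\pm1$, we have $J_1\le J_2+J_3$.

\begin{lemma}\label{Geo}
Suppose that all $r_n>0$ and $|\Phi|\lesssim\kappa A^{-5}$. Then, for some permutation $(k,l,o)$ of $(1,2,3)$, either
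\begin{align*}
\text{\emph{(I)}}\quad&\pm\Phi=p_\ee(r_k)-p_\ee(r_l)-p_\ii(r_o),\qquad\text{or}\\
\text{\emph{(II)}}\quad&\pm\Phi=p_\ee(r_o)-p_\ii(r_k)-p_\ii(r_l).
\end{align*}
In case \emph{(I)}, $J_o\gtrsim\kappa A^{-5}$. In case \emph{(II)}, $D_o\gtrsim A^{-1}$; if $D=D_k$ then $J_k,J_o\gtrsim1$, and likewise with $l$ in place of $k$.

If moreover $r_2,r_3\ge C_*\max(1,r_1/2)$, then \emph{(I)} holds with $o=1$, and all $D_n\gtrsim r_1$.
\end{lemma}

\begin{proof}
We have $|\Phi|\lesssim A^{-3}\min_np_{a_n}(r_n)\lesssim A^{-2}$, so the signs are not all equal. Write $\pm\Phi=p_a(r)-p_b(r')-p_{b'}(r'')$, where $r\le r'+r''$. If all three branches are $\ii$ and $r'\le r''$, then
\[
|\Phi|\ge r'\big(q_\ii(r')-q_\ii(r'+r'')\big)\gtrsim\kappa A^{-4}.
\]
If $b=\ee$ and $p_a\le p_{b'}$ as functions, then $p_a(r)\le p_{b'}(r'')+c_\ee r'$. Hence $|\Phi|\ge p_\ee(r')-c_\ee r'\gtrsim A^{-1}$. Both situations are excluded, which leaves (I) and (II).

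In case (I), $p_\ee(r_k)-p_\ee(r_l)=(1+O(A^{-3}))p_\ii(r_o)$. Thus $r_k-r_l\gtrsim r_o$, and
\[
J_o\ge p_\ee'(r_k)-p_\ee'(r_l)\gtrsim r_oA^{-3}\gtrsim\kappa A^{-5}.
\]
In case (II), $c_\ee D_o\ge p_\ee(r_o)-c_\ee r_o-|\Phi|\gtrsim A^{-1}$. For $D=D_k$ we compute $J_k=p_\ee'(r_o)+p_\ii'(r_l)$ and $J_o=p_\ii'(r_k)+p_\ii'(r_l)$.

Under the last hypothesis, $|\Phi|\gtrsim r_2$ unless $a_2=a_3$ and $\iota_2=-\iota_3$. So (I) holds with $o=1$. For large $C_*$, the ratio $|r_2-r_3|/r_1$ is at most slightly larger than $c_0/c_\ee<1$.
\end{proof}

Analytic continuation to $s=\infty$ shows that
\begin{equation}\label{nonconst}
s\mapsto p_\ee(s+s_0)\pm p_\ii(s)\quad\text{is constant on no interval, for any }s_0 .
\end{equation}

\begin{lemma}\label{Col}
Let $g_n\ge0$ be supported in $r_n\simeq\lambda_n\lesssim A$, so that $\kappa$ is essentially constant. For $|\tau|\lesssim\kappa A^{-5}$ and $d>0$ put
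\[
W=(\kappa/d)^{1/2}\int_{D\le d}g_1g_2g_3\,\delta(\Phi-\tau)\,dr .
\]
Then $W\lesssim A^C\prod\|g_n\|_{L^2}$. If $\lambda_1\gtrsim1/A$, then also $W\lesssim A^Cd^\gamma\|g_1\|_{L^\infty}\|g_2\|_{L^2}\|g_3\|_{L^2}$ for some $\gamma>0$.
\end{lemma}

\begin{proof}
Let $\sigma_n$ be the supremum over $r_n$ of the integral of $\mathbf 1_{D\le d}\,\delta(\Phi-\tau)$ in the other two variables, over the supports. The map from these variables to $(\Phi,D)$ is semialgebraic, so it has bounded multiplicity where $J_n\ne0$. Thus $\sigma_n\lesssim d/\inf J_n$.

By Lemma \ref{Geo} there is an index $n$ with $a_n=\ii$ and $\kappa\sigma_n\lesssim A^Cd$. In case (II) with $D=D_o$, this holds because $d\gtrsim1/A$ and $\sigma_k\lesssim A$. Apply Cauchy--Schwarz to $g_n$ and the product of the other two factors. In the second integral, the delta function is integrated in $r_n$, where $p_\ii'\simeq1$. This proves the first bound.

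For the second bound we may assume $d\le A^{-C}$ with $C$ large. Then $J_o\gtrsim\kappa A^{-5}$ in both cases. By Cauchy--Schwarz it suffices to prove $\kappa\sigma_2\sigma_3\lesssim A^Cd^{1+2\gamma}$.

Let $n\in\{2,3\}$ with $n\ne o$. The two variables other than $r_n$ belong to different branches. Integrate the delta function in $r_1$, at a cost $O(A)$. Since $D\le d$, the remaining variable is confined, up to a sign and a translation, to a set
\[
\{s:\ |p_\ee(s\pm r_n)\pm p_\ii(s)\pm\tau|\lesssim d\}.
\]
By \eqref{nonconst} and Lemma \ref{Sub}, used with a small negative power of $d$ as the large parameter, we get $\sigma_n\lesssim Ad^{2\gamma}$.

If $o\in\{2,3\}$, combine this with $\kappa\sigma_o\lesssim A^5d$. If $o=1$, split the domain according to whether $J_2\ge J_1/2$ or $J_3\ge J_1/2$, and argue in the same way on each part.
\end{proof}

Away from collinear triangles, a large angular frequency produces cancellation.

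\begin{lemma}\label{Osc}
There is $C_1$ such that the following holds for large $B$ and for $\Phi$ of the form \emph{(I)} or \emph{(II)}. Let the $f_n$ have spatial frequency $\le B$. Let $f_1$ have angular frequencies $|\ell_1|\le B$, and let $f_2$ have angular frequencies $|\ell_2|\ge B^{C_1}$. Then, for $|\tau|\le B^{-C_1}$,
\[
\Big|\int_{\xi_1+\xi_2+\xi_3=0}\big(1-\varphi(B\,\xi_1\wedge\xi_2)\big)\,\delta(\Phi-\tau)\prod_n\hat f_n(\xi_n)\Big|\lesssim B^{-1}\prod_n\|f_n\|_{L^2}.
\]
\end{lemma}

\begin{proof}
We use the variables $\omega_n=\iota_np_{a_n}(r_n)$, with $\omega_1=\tau-\omega_2-\omega_3$. Let $Z_1=\partial_{\omega_2}-\partial_{\omega_3}$, $Z_2=\partial_{\omega_3}$ and $Z_3=\partial_{\omega_2}$, so that $Z_nr_n=0$. Put $F=Z_1Z_2Z_3\Theta$. This function is semialgebraic, and analytic on the open set of nondegenerate triangles.

\medskip
\textbf{Step 1.} \emph{For $\tau=0$, $F$ vanishes on no open set.}
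Take a component $\mathcal U$ of the set of nondegenerate triangles. Starting from a point of $\mathcal U$, keep $r_l$ fixed and increase the remaining ion frequency. The third side increases too, but since $c_0<c_\ee$ the triangle inequality eventually fails. We can do this for an interval of values of $r_l$. So the semialgebraic set $\partial\mathcal U$ contains an arc on which all sides are positive and one of the $D_n$, which we call $D$, vanishes.

On this arc $J_o\ne0$, that is, $Z_oD\ne0$. Suppose $Z_nD$ vanished on a subarc for some $n\ne o$. Then $r_n$ would be constant there, contradicting \eqref{nonconst}. So $Z_1D\,Z_2D\,Z_3D\ne0$ at some point of the arc. Near that point, Heron's formula gives $\Theta=\text{const}+e\sqrt D$, with $e$ analytic and nonzero. Hence
\[
F=\tfrac38\,e\,D^{-5/2}Z_1D\,Z_2D\,Z_3D+O(D^{-3/2}),
\]
and $F\not\equiv0$ on $\mathcal U$.

\medskip
\textbf{Step 2.} By \eqref{polar}, it suffices to bound
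\[
\mathcal J=\iint e^{\pm i\ell_2\Theta}\,\mathfrak a\;G_1(\omega_2+\omega_3)G_2(\omega_2)G_3(\omega_3)\,d\omega_2d\omega_3,\qquad\|G_n\|_{L^2}=1,
\]
by any prescribed negative power of $B$. The amplitude $\mathfrak a$ contains $e^{\pm i\ell_1\Theta'}$. It is supported where all $r_n\lesssim B$ and, by \eqref{heron}, all $D_n\ge B^{-C}$. On a $B^{-C}$-neighborhood of this set, the derivatives of $\mathfrak a$ and $\Theta$ up to order ten, including those in $\tau$, are $O(B^C)$.

Let $\epsilon$ be a large negative power of $B$, and assume $|\tau|\le\epsilon^2$. Use a smooth partition of unity by squares of side $\simeq\epsilon^2$. Let $\mathcal Z$ be the union of the squares on which $|F|\le\epsilon$ somewhere. By Step 1 and Lemma \ref{Sub}, a suitable choice of $\epsilon$ makes $|\mathcal Z|$ smaller than any prescribed power of $1/B$. By Young's inequality, $\|G_1G_2G_3\|_{L^{4/3}(\mathbb R^2)}\le1$. So these squares contribute $O(B^C|\mathcal Z|^{1/4})$.

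On each of the other squares, apply Cauchy--Schwarz in $\omega_2+\omega_3$. The square of its contribution is at most
\[
\int\Big|\iint e^{\pm i\ell_2(\Theta(\omega_2+s,\omega_3-s)-\Theta(\omega_2,\omega_3))}\mathfrak a_s\,G_2^s(\omega_2)G_3^{-s}(\omega_3)\,d\omega_2d\omega_3\Big|\,ds .
\]
Here $G^s=G(\cdot+s)\bar G$, and $\mathfrak a_s$ is the corresponding product of amplitudes. The difference of angles, divided by $s$, has $C^6$ norm $O(B^C)$ and mixed derivative at least $\epsilon$ in absolute value. H\"ormander's $L^2$ estimate \cite[Ch.~IX]{Ste}, whose $TT^*$ proof gives constants polynomial in these bounds, shows that the inner integral is
\[
\lesssim(B/\epsilon)^C|\ell_2s|^{-1/2}\|G_2^s\|_{L^2}\|G_3^{-s}\|_{L^2}.
\]
The product of the two norms has integral at most one in $s$. For $|s|\le|\ell_2|^{-1/3}$ we use instead that the inner integral is $O(B^C)$. Altogether these squares contribute $O((B/\epsilon)^C|\ell_2|^{-1/6})$, which suffices if $C_1$ is large.
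\end{proof}

\subsection{Proof of Theorem \ref{Tri}}

Decompose each factor of \eqref{fact} into frequencies $\lambda_n$. By Bernstein's inequality, the terms with $\min\lambda_n\le(TA)^{-C}$ are negligible. There remain $O(A^3)$ terms of the form
\[
\kappa^{1/2}\iint u_1u_2u_3\,dx\,dt,
\]
where $u_1,u_2,u_3$ come from $V,w,y$. The multipliers cost another $O(A^3)$. So in (b), and in the coefficient of $\|w\|_I$ in (c), it suffices to gain $A^{-10}$.

Extend the $u_n$ by zero outside $I$. In case (b), extend $u_1$ instead as $\chi(t/T)$ times the free wave, where $\chi\in C_c^\infty(1/4,4)$ equals $1$ on $[1/2,2]$. Let $B$ be a large power of $A$, chosen below, and split $u_n=u_n^<+u_n^>$ at $\mu=\kappa B^{-C_1-5}$. In case (b),
\begin{equation}\label{reg}
\|u_1\|_{L^2L^\infty}\lesssim A^CT^{-1/2},\qquad\|u_1^>\|_{L^2L^2}\lesssim A^C\mu^{-1}T^{-1/2}.
\end{equation}

\medskip
\textbf{High modulations.} Write
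\[
u_1u_2u_3-u_1^<u_2^<u_3^<=u_1u_2u_3^>+u_1u_2^>u_3^<+u_1^>u_2^<u_3^< .
\]
The three terms contribute at most $\kappa^{1/2}$ times, respectively,
\begin{gather*}
\|u_1\|_{L^2L^\infty}\|u_2\|_{L^\infty L^2}\|u_3^>\|_{L^2L^2},\qquad
\|u_1\|_{L^2L^\infty}\|u_2^>\|_{L^2L^2}\|u_3\|_{L^\infty L^2},\\
A^{1/2}\|u_1^>\|_{L^2L^2}\|u_2\|_{L^\infty L^2}\|u_3^<\|_{L^2_tL^\infty_rL^2_\theta}.
\end{gather*}
In the last one we placed $u_1^>$ in $L^\infty_\theta$. Since $\kappa/\mu=A^C$, these bounds are acceptable for (a), by \eqref{mod} and \eqref{str}.

For (c), use $\|u_2^>\|_{L^2L^2}\lesssim\mu^{-1}\|u_2\|_*$ in the second term. The extra factor $\kappa^{-1/2}$ is cancelled by \eqref{str} for $u_1$, because $p_{a_1}(\lambda_1)\lesssim\kappa$.

For (b) we may assume $\lambda_3\le\lambda_2$. Then $\lambda_1,\lambda_2\gtrsim1/A$, so $p_{a_3}(\lambda_3)\lesssim A^2\kappa$. By \eqref{reg}, all three terms are $O(A^CT^{-1/2}\|u_2\|_I\|u_3\|_I)$.

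\medskip
\textbf{Low modulations.} Take the Fourier transform in space and time. By \eqref{mod}, the integral of $u_1^<u_2^<u_3^<$ is a superposition, of total mass $O(\log^3T)$, of forms \eqref{polar} with $\fm=\delta(\Phi-\tau)$ and $|\tau|\le6\mu$. So Lemma \ref{Geo} applies.

For (a), sum the first bound of Lemma \ref{Col} over the $O(A)$ dyadic values of $D\ge d_0=(TA)^{-C}$. On the region $\min D_n\le d_0$, use \eqref{polar} at each fixed time instead. This region contributes $O(TA^Cd_0^{1/2})\prod\|u_n\|_I$, and (a) is proved.

For (b) and (c), insert the cutoff $\varphi(B\,\xi_1\wedge\xi_2)$. On its support $\min D_n\lesssim B^{-1/2}$, by \eqref{heron}. In case (b), the second bound of Lemma \ref{Col} gives the factor $A^CB^{-\gamma/2}$. In case (c), Lemma \ref{Geo} gives $\lambda_1\simeq\min D_n\lesssim B^{-1/2}$. Since $p_\ee'\simeq1$ at $r_2$ and $r_3$,
\[
(\kappa/\lambda_1)^{1/2}\int g_1g_2g_3\,\delta(\Phi-\tau)\,dr\lesssim A\|g_1\|_{L^1}\|g_2\|_{L^2}\|g_3\|_{L^2}\lesssim AB^{-1/4}\prod_n\|g_n\|_{L^2}.
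\]
In the complementary part, the angular frequencies $|\ell_2|\ge B^{C_1}$ give the factor $A^CB^{-1}$, by Lemma \ref{Osc}. The exponents $C$ in this paragraph do not depend on the choice of $B$. We now fix $B$ so that all these factors are at most $A^{-10}$.

In the remaining term, $|\xi_1\wedge\xi_2|\ge1/B$ and $|\ell_2|\le A^C$. In particular all $\lambda_n$, and $\mu$, are at least $A^{-C}$. Divide the symbol by $\xi_1\wedge\xi_2$ and apply Lemma \ref{Null}. The term is at most
\[
A^C\|u_1^<\|_{L^2L^\infty}\|u_2\|_{L^\infty L^2}\|\jb x^{-1}u_3^<\|_{L^2L^2}.
\]
By Lemma \ref{Str} this is acceptable for (c). In case (b) it is $O(A^CT^{-1/2}\|u_2\|_I\|u_3\|_I)$, by \eqref{reg} and Bernstein's inequality. Finally choose $\delta$ so small that $A^CT^{-1/2}\le A^{-10}$. \qed

\section{The $L^2$-type norm}\label{SecL2}

Let $U\in C([0,t^*];H^N_\Gamma)$ be a solution with data as in Theorem \ref{Main}(i). For $j\ge1$ let $I_j=[2^j-2,2^{j+1}-2]\cap[0,t^*]$. Define $\|z\|_X=\E+\mathcal V$, where
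\[
\E=\sup_{t,M}M^N\|S_Mz(t)\|_{L^2},\qquad\mathcal V=\sup_{j,M}(j+M)^K[S_Mz]_{I_j}.
\]
In this section and in Section \ref{SecVar} we assume
\begin{equation}\label{boot}
\|z\|_X\le\ep_1,\qquad\ep\le\ep_1\ll1 .
\end{equation}

\begin{proposition}\label{En}
Under \eqref{boot}, $\E\lesssim\ep$.
\end{proposition}

We work on one interval $I=I_j$, with $T=2^j$.

\subsection{Consequences of the bootstrap assumption}

Let
\[
\alpha_R(t)=\sum_\lambda\|L^{-1/2}P_\lambda S_Rz(t)\|_{L^\infty},\qquad\alpha=\sum_RR^{K/4+1}\alpha_R .
\]
Bernstein's inequality gives $\alpha\lesssim\E$. Expand $h$ in powers of $\rho$, and use \eqref{prod}, the relation $\rho=\varrho-\Pi h$, and continuity in time. This gives
\begin{equation}\label{phys}
\|(\rho,\varrho,v)\|_{\mathcal A}\lesssim\alpha,\quad\|(\rho,\varrho,v,\nabla\phi)\|_{\mathcal B}\lesssim\E,\quad\|h\|_{\mathcal A}\lesssim\alpha^2,\quad\|h\|_{\mathcal B}\lesssim\alpha\E .
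\end{equation}
For $\nabla\phi$ we used that $\mathbf k^TL^{-1}$ is bounded. The operators applied to the products in \eqref{defC} map $H^{-1/2}$ to $L^2$, so
\begin{equation}\label{cubic}
\|S_M\mathcal C\|_{L^2}\lesssim\alpha^2\E M^{-N}.
\end{equation}
Apart from the term containing $h$, the function $L^{1/2}z$ is a bounded multiplier applied to $U$. Hardy's inequality $\||\nabla|^{-s}f\|_{L^2}\lesssim\||x|^sf\|_{L^2}$, for $s=1/2$ and $s=3/4$, therefore gives
\begin{equation}\label{data}
\|S_Mz(0)\|_{L^2}\lesssim\ep M^{-N},\qquad\|P_{\le\lambda}z(0)\|_{L^2}\lesssim\ep\lambda^{1/4}.
\end{equation}

\begin{lemma}\label{Dec}
On $I$ we have $z=z^\flat+z^\sharp$, where
\[
\|S_Mz^\sharp\|_I\lesssim\ep_1(j+M)^{1-K},
\]
and $z^\flat/\ep_1$ is a $T^\delta$-regular free wave of joint frequency at most $2j$. For $j\lesssim1$, $z^\flat=0$.
\end{lemma}

\begin{proof}
We may assume that $j$ is large. Let $f=e^{itL}z$. Let $t_0$ be the left endpoint of $I_{\lfloor\theta j\rfloor}$, where $\theta>0$ is small. Sum the bound on $\mathcal V$ over the intervals between $t_0$ and $I$, and use the bound on $\E$ for $M\gtrsim j$. This shows that the profile $f(t)-S_{\le j}f(t_0)$ obeys the bound required of $z^\sharp$. It remains to approximate $S_{\le j}f(t_0)$ within $O(\ep_1/t_0)$ in $L^2$.

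At low frequencies the right side of \eqref{eqz} consists of bounded multipliers applied to $\rho v$, $|v|^2$ and $h$, which are $O(\ep_1^2)$ in $L^1$. With \eqref{data} this gives $\|P_{\le t_0^{-4}}z(t_0)\|_{L^2}\lesssim\ep_1/t_0$.

Next consider the energy density
\[
\mathfrak e=\sum_a\big(\tfrac12m_an_a|v_a|^2+T_a(n_a\ln n_a-\rho_a)\big)+\tfrac12|\nabla\phi|^2\simeq|U|^2 .
\]
If $\mathbb P$ is the Leray projection, then
\[
\partial_t\mathfrak e+\dv\sum_an_av_a\big(\tfrac12m_a|v_a|^2+T_a\ln n_a\big)=-\nabla\phi\cdot\mathbb P\sum_ae_a\rho_av_a .
\]
Let $\chi=1-\varphi(|x|/s)$ with $s\ge1$. Then $\mathbb P(\chi\nabla\phi)=[\mathbb P,\chi]\nabla\phi$. The commutator has kernel $O(s^{-1/2}|x-y|^{-3/2})$, so it maps $L^2$ to $L^4$ with norm $O(s^{-1/2})$. Hence $\int\chi\,\mathfrak e(t_0)\lesssim\ep_1^2t_0s^{-1/2}$.

Take $s=t_0^{24}$. In \eqref{defz}, with $\psi=\Delta^{-1}\dv v$, cut $\rho$, $h$ and $v$ off to $|x|\le2s$ at time $t_0$. Then apply $S_{\le j}(1-P_{\le t_0^{-4}})e^{it_0L}$. The multipliers are $O(t_0^4)$, so the result differs from $S_{\le j}f(t_0)$ by $O(\ep_1/t_0)$. Its Fourier transform has derivatives $O(\ep_1t_0^C)$ up to order ten.

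With another error of the same size, remove smoothly a $t_0^{-C}$-neighborhood of the finitely many circles on which $p_\ii''=0$. Call the result $f^\flat$. On its Fourier support the Hessian determinants $p_a'p_a''/r$ are at least $t_0^{-C}$ in absolute value. Stationary phase gives $\|e^{-itL}f^\flat\|_{L^\infty}\le\ep_1t_0^C/|t|$. Choose $\theta<\delta/C$ and put $z^\flat=e^{-itL}f^\flat$.
\end{proof}

Apply \eqref{str} and Bernstein's inequality to $z^\sharp$, and the pointwise decay to $z^\flat$. For large $K$ we get
\begin{equation}\label{alpha}
\|\alpha\|_{L^2(I)}+\|\alpha\|_{L^\infty(I)}\lesssim\ep_1j^{-K/2}.
\end{equation}
For a pump $V$ put
\[
\beta(V)=\|V\|_{L^2L^\infty}+\|V\|_{L^\infty L^\infty}+\|(\partial_t+i\iota p_a)V\|_{L^1L^\infty},
\]
with norms taken over $I$. By \eqref{eqz}, \eqref{prod} and \eqref{phys}, the last integrand is $O(R^{1-K/4}\alpha^2)$. For $\lambda\le T^{-2}$ it is also $O(\lambda R^{-N}\ep_1^2)$. Summing over all pumps, we find
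\begin{equation}\label{pumps}
\sum_VR^{K/8}\beta(V)\lesssim\ep_1j^{-K/2}.
\end{equation}
Finally, apply Theorem \ref{Tri}(a) to $z^\sharp$ with $A=j+R$, and Theorem \ref{Tri}(b) to $z^\flat$. If $w$ and $y$ have spatial frequency $\lesssim R$, then
\begin{equation}\label{semi}
\Big|\int_I\jb{Q(S_Rz,w),y}\,dt\Big|\lesssim\ep_1(j+R)^{-3K/4}\|w\|_I\|y\|_I .
\end{equation}

\subsection{Estimates with loss of spatial derivatives}

A \emph{piece} of $z_b$ at level $M$ is a sum of boundedly many functions
\[
w=\mathsf Pz_b,\qquad\mathsf P=\chi_1(-i\nabla)\chi_2(-i\Omega/M)\tilde S_M,
\]
where $\chi_1$ ranges over a bounded set of symbols of order zero, and $\chi_2$ over a bounded subset of $C_c^\infty$. For example, $S_Mz_b$ and $P_\Lambda S_Mz_b$ with $\Lambda\ge1$ are pieces.

\begin{lemma}\label{Piece}
Every piece satisfies $\|(\partial_t+ip_b+v_b\cdot\nabla)w\|_{L^2}\lesssim\alpha\E M^{-N}$.
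\end{lemma}

\begin{proof}
We use \eqref{cubic} and the first sum in \eqref{split}. Put $v^R=v_b[S_Rz]$. By Lemma \ref{Alg}(i) and \eqref{fact}, the map $u\mapsto2Q(S_Rz,u)_b+v^R\cdot\nabla u_b$ has norm $O(R^C\alpha_R)$ on $L^2$. After applying $\mathsf P$, only inputs of joint frequency $\gtrsim M$ and $\lesssim\max(M,R)$ contribute.

The terms with $R\gtrsim M$ are therefore $O(R^C\alpha_R\E M^{-N})$, and so is $v^R\cdot\nabla w$ for such $R$. For $R\ll M$ it remains to bound $[\mathsf P,v^R\cdot\nabla]z_b$. The commutator with a symbol of order zero has norm $O(R^C\alpha_R)$. The commutator with a function of $\Omega/M$ gains $R^C/M$, because $v^R\cdot\nabla$ shifts angular frequencies by $O(R)$. This compensates the derivative, and we sum in $R$.
\end{proof}

The next bound loses spatial derivatives but no angular derivative.

\begin{lemma}\label{Top}
For $\Lambda,M\ge1$ we have $\|P_{\le\Lambda}S_Mz\|_I\lesssim(j\Lambda)^{C_0+1}\E M^{-N}$.
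\end{lemma}

\begin{proof}
Let $\mathcal Y=\sup_{\Lambda,M}M^N(j\Lambda)^{-C_0-1}\|P_{\le\Lambda}S_Mz\|_I$. By Lemma \ref{Piece} and \eqref{alpha},
\[
\|P_{\le4\Lambda}\tilde S_Mz\|_*\lesssim\Lambda\E M^{-N}.
\]
In particular $\mathcal Y$ is finite. We use \eqref{dual} and \eqref{split}. The term $\mathcal C$ contributes $O(\E M^{-N})$. By \eqref{semi}, the term $\mathcal R$ contributes at most
\[
\sum_R\ep_1(j+R)^{-3K/4}(jR)^{C_0+1}\mathcal YM^{-N}\lesssim\ep_1\mathcal YM^{-N}.
\]
The term $\HH_Rz$ occurs only if $R\ll\min(\Lambda,M)$, and its input is then $\Pi_RP_{\le4\Lambda}\tilde S_Mz$. Apply Theorem \ref{Tri}(c) with $A=j\Lambda$. Since $\|S_Rz\|_I\lesssim\ep_1R^{-K}$, these terms contribute at most
\[
\ep_1\big((j\Lambda)^{C_0+1}\mathcal Y+(j\Lambda)^{C_0}\Lambda\E\big)M^{-N}.
\]
Thus $\mathcal Y\lesssim\E+\ep_1\mathcal Y$.
\end{proof}

Combining this with \eqref{semi}, we obtain for every $y$
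\begin{equation}\label{rem}
\Big|\int_I\jb{S_M\mathcal R,y}\,dt\Big|\lesssim\ep_1\E M^{-N}\sum_R(j+R)^{-K/2}\|P_{\le4C_*R}\,y\|_I .
\end{equation}

\subsection{Normal forms and local energy decay}

Put
\[
\LL=\sup_{\Lambda,M\ge1}M^N\|\jb x^{-1}P_\Lambda S_Mz\|_{L^2(I;L^2)}<\infty .
\]
Frequency cutoffs at scales $\gtrsim1$ and angular cutoffs are bounded on this weighted space. So a piece at level $M$ and of frequency $\simeq\Lambda\gg1$ has weighted norm $O(\LL M^{-N})$.

\begin{lemma}\label{HL}
Let $V$ be a pump, and let $w,w'$ be pieces of $z_b,z_{b'}$ at level $M$.

\emph{(i)} If $\fm$ is divisible, then
\[
\Big|\int_I\jb{T_\fm(V,w^{\iota'}),w'}\,dt\Big|\lesssim R^C\beta(V)\,\E^2M^{-2N}.
\]

\emph{(ii)} Let $\fm\in p_a(\lambda)\Sy^0$ be supported in $|\xi|\simeq\Lambda\lesssim M$, let $w'$ have frequency $\simeq\Lambda$, and let $\zeta$ be as in Lemma \ref{Mult}. Then
\[
\Big|\int_I\jb{T_\fm(V,w^{\iota'}),\zeta w'}\,dt\Big|\lesssim R^C\beta(V)\,\frac M\Lambda\,\E(\E+\LL)M^{-2N}.
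\]
\end{lemma}

\begin{proof}
In (ii), split $\fm$ by Lemma \ref{Alg}(ii). By Lemma \ref{Null}, the null form contributes at most
\[
R^C\Lambda^{-1}(R\Lambda+M\lambda)\|V\|_{L^2L^\infty}\|w\|_{L^\infty L^2}\|\jb x^{-1}w'\|_{L^2L^2},
\]
which is acceptable. It remains to treat $\fm=\Phi\fn$ in both cases, with $\zeta=1$ in (i).

Write $\mathsf T=T_\fn(V,\cdot)$ and $u=w^{\iota'}$. By Lemma \ref{Piece},
\begin{align*}
\frac d{dt}\jb{\mathsf Tu,\zeta w'}={}&-i\jb{T_\fm(V,u),\zeta w'}+\jb{\mathsf Tu,i[p_{b'},\zeta]w'}\\
&-\jb{\mathsf T(v_b\cdot\nabla u),\zeta w'}-\jb{\mathsf Tu,\zeta v_{b'}\cdot\nabla w'}\\
&+O\Big(R^C\big(\|(\partial_t+i\iota p_a)V\|_{L^\infty}+\alpha\|V\|_{L^\infty}\big)\E^2M^{-2N}\Big).
\end{align*}
The second line can be absorbed in the third. In the nondiagonal case this is because $\mathsf T$ has order $-1$. In the diagonal case the second line equals
\[
\jb{[v_b\cdot\nabla,\mathsf T]u,\zeta w'}+\jb{\mathsf Tu,\dv(\zeta v_b)w'},
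\]
and the commutator has order zero. By Lemma \ref{Mult}, the term with $[p_{b'},\zeta]$ has time integral $O(R^C\beta(V)\E\LL M^{-2N})$; it vanishes in (i). Now integrate over $I$ and use \eqref{alpha}.
\end{proof}

The symbols of $\HH_R$ are rotation invariant and lie in $p_a(\lambda)\Sy^1$. If $V$ has angular frequency $\ell_1$, moving $S_{\le M}$ through $T_\fm(V,\cdot)$ changes $\varphi(|\xi|/M)\varphi(\ell/M)$ into $\varphi(|\xi+\eta|/M)\varphi((\ell+\ell_1)/M)$. Here $|\eta|,|\ell_1|\lesssim R\ll M$. Consequently
\begin{equation}\label{comm}
\begin{gathered}
[S_M,\HH_R]z\ \text{ is a sum of terms }\ T_\fm(V,w^{\iota'}),\\
\text{with }w\text{ a piece at level }M\text{ and }\fm\in M^{-1}p_a(\lambda)\Sy^1,
\end{gathered}
\end{equation}
with boundedly many terms for each pump.

\begin{lemma}\label{Mor}
We have $\LL\lesssim j^C\E$.
\end{lemma}

\begin{proof}
Let $w=P_\Lambda S_Mz_b$ and let $\Lambda_0$ be a large constant. For $\Lambda\le\Lambda_0$, use \eqref{le} and Lemma \ref{Top}. Assume now $\Lambda>\Lambda_0$. For $s\ge s_0=1+M/\Lambda$ consider the Morawetz functional \cite{Mor}
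\[
\mathcal M=\re\sum_k\jb{\mathsf p_kw,\zeta_kw},\qquad\zeta_k=\frac{x_k}{(s^2+|x|^2)^{1/2}},
\]
where $\mathsf p_k$ is the multiplier with symbol $\partial_{\xi_k}p_b(|\xi|)$. Then
\[
\mathcal M'=\re\sum_k\jb{\mathsf p_kw,i[p_b,\zeta_k]w}+\re\sum_k\jb{P_\Lambda S_M(Q(z,z)+\mathcal C)_b,(\mathsf p_k\zeta_k+\zeta_k\mathsf p_k)w}.
\]
As matrices, $\nabla\zeta\ge s^2(s^2+|x|^2)^{-3/2}$, and $|\nabla^2\zeta|\lesssim\jb x^{-2}$. Expand $\zeta_k$ to first order against the kernel used in Lemma \ref{Mult}. The first sum is then at least
\[
\int\frac{s^2}{(s^2+|x|^2)^{3/2}}\sum_k|\mathsf p_kw|^2dx-O\big(\Lambda^{-1}\|\jb x^{-1}w\|_{L^2}^2\big).
\]

We integrate the second sum over $I$. The term $\mathcal C$ gives $O(\E^2M^{-2N})$. So does $\mathcal R$, by \eqref{rem} and Lemmas \ref{Mult} and \ref{Top}, because only $R\gtrsim\Lambda$ contributes.

By Lemma \ref{Alg}(i) and \eqref{comm}, $P_\Lambda S_M(\HH_Rz)_b$ is a sum of terms covered by Lemma \ref{HL}(ii) and, when $\Lambda\gg C_*R$, of the term $-v^R\cdot\nabla w$. The latter contributes the real part of
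\[
\sum_k\jb{[v^R\cdot\nabla,\mathsf p_k]w+(\dv v^R)\mathsf p_kw,\zeta_kw}+\sum_k\jb{\mathsf p_kw,(v^R\cdot\nabla\zeta_k)w}.
\]
The first sum is again covered by Lemma \ref{HL}(ii). The second has time integral $O(\|v^R\|_{L^2L^\infty}\E\LL M^{-2N})$. With \eqref{pumps} we conclude that
\[
M^{2N}\int_I\int\frac{s^2\sum_k|\mathsf p_kw|^2}{(s^2+|x|^2)^{3/2}}\,dx\,dt\lesssim\E^2+\Lambda_0^{-1}\LL^2+s_0\,\ep_1\E(\E+\LL).
\]
Divide by $s$ and sum over $s=2^ks_0$, $k\ge0$. Since $|\nabla p_b|\simeq1$ at frequency $\Lambda$, we get
\[
M^{2N}\|(s_0+|x|)^{-1}w\|_{L^2L^2}^2\lesssim\E^2+\Lambda_0^{-1}\LL^2+\ep_1\E(\E+\LL).
\]
If $s_0\gg1$, then $w$ has angular frequencies $\gtrsim M$, and so
\[
\int_{|x|\le s_0}\frac{|w|^2}{|x|^2}\lesssim M^{-2}\int_{|x|\le s_0}|\nabla w|^2\lesssim\frac{\Lambda^2s_0^2}{M^2}\int\frac{|w|^2}{(s_0+|x|)^2}.
\]
Thus in all cases $(s_0+|x|)^{-1}$ may be replaced by $\jb x^{-1}$. Take the supremum over $\Lambda$ and $M$, and absorb the terms containing $\LL$.
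\end{proof}

\subsection{The energy estimate}

\begin{proof}[Proof of Proposition \ref{En}]
By \eqref{eqz} and \eqref{split},
\[
\frac12\frac d{dt}\|S_Mz\|_{L^2}^2=\re\Big\langle S_M(\mathcal C+\mathcal R)+\sum_R\HH_RS_Mz+\sum_R[S_M,\HH_R]z,\ S_Mz\Big\rangle .
\]
We claim that the integral of each term over $I$, or over any subinterval, is $O(\ep_1j^{-2}\E^2M^{-2N})$.

For $\mathcal C$, use \eqref{cubic} and \eqref{alpha}. For $\mathcal R$, use \eqref{rem} and Lemma \ref{Top}. For $\HH_RS_Mz$, use Lemma \ref{Alg}(iii), Lemma \ref{HL}(i) and \eqref{pumps}.

Decompose the symbols in \eqref{comm} into the ranges $|\xi|\simeq\Lambda\lesssim M$, where they lie in $(\Lambda/M)p_a(\lambda)\Sy^0$. The ranges $\Lambda\le M/T$ contribute at most $R^C\|V\|_{L^\infty L^\infty}\E^2M^{-2N}$ for each pump, since $|I|\le T$. There are $O(j)$ other ranges. In these, the factor $\Lambda/M$ cancels the loss in Lemma \ref{HL}(ii). By Lemma \ref{Mor} and \eqref{pumps}, the total is $O(\ep_1j^{C-K/2}\E^2M^{-2N})$. This proves the claim.

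Summing in $j$ and using \eqref{data}, we obtain $\E^2\lesssim\ep^2+\ep_1\E^2$.
\end{proof}

\section{The variation bound and end of the proof}\label{SecEnd}

\subsection{Estimating the variation}\label{SecVar}

\begin{proposition}\label{Var}
Under \eqref{boot}, $\mathcal V\lesssim\ep+\ep_1^2$.
\end{proposition}

\begin{proof}
If $M\ge j$, Lemma \ref{Top} and Proposition \ref{En} give
\[
[S_Mz]_{I_j}\lesssim\ep M^{2C_0+2-N}\lesssim\ep M^{-K}.
\]
If $M<j$, we use \eqref{dual}. The term $\mathcal C$ contributes $O(\ep_1^3j^{-K})$, by \eqref{cubic} and \eqref{alpha}. Write
\[
Q(z,z)=Q(z^\flat,z+z^\sharp)+Q(z^\sharp,z^\sharp).
\]
In the first term only frequencies $\lesssim j$ occur, so Theorem \ref{Tri}(b) bounds its contribution by $\ep_1^22^{-\delta j}$. By Theorem \ref{Tri}(a) and Lemma \ref{Dec}, the second contributes at most
\[
\ep_1^2\sum_{M_1,M_2}(j+M_1+M_2)^{C_0}(j+M_1)^{1-K}(j+M_2)^{1-K}\lesssim\ep_1^2j^{C_0+3-2K}\le\ep_1^2j^{-K}.\qedhere
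\]
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{Main}(i)]
In the variables $(\ln n_a,v_a)$, the system \eqref{EP} is symmetrizable hyperbolic. It is coupled to the equation
\[
\partial_t\nabla\phi=\nabla\Delta^{-1}\dv\sum_ae_an_av_a,
\]
which has order zero. The system commutes with Euclidean motions. The classical energy method \cite{Kat} therefore gives a unique local irrotational solution in $C_tH^N_\Gamma$, which continues as long as $\|U\|_{H^{N-1}_\Gamma}$ stays small.

By \eqref{eqz} at low frequencies and \eqref{defz} at high frequencies, $z\in C_tH^N_\Gamma$ and $\partial_t(e^{itL}z)\in C_tH^{N-1}_\Gamma$. So $\|z\|_X$ is continuous in $t^*$, and it is $O(\ep)$ at $t^*=0$. Propositions \ref{En} and \ref{Var} improve \eqref{boot} if $\ep_1$ is a large multiple of $\ep$ and $\ep$ is small. Hence $\|z\|_X\lesssim\ep$ throughout the lifespan. By \eqref{phys}, $\|U\|_{H^{N-1}_\Gamma}\lesssim\ep$, so the solution is global.

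The assertions on $\|(\rho,v)\|_{W^{1,\infty}}$ follow from \eqref{phys} and \eqref{alpha}. The bound on $\mathcal V$ is summable in $j$, so each $S_Me^{itL}z(t)$ converges in $L^2$. Together with the bound on $\E$, this shows that $L^{1/2}e^{itL}z(t)$ converges in $H^{N-1}_\Gamma$. Finally, $\varrho-\rho=\Pi h\to0$ in $H^{N-1}_\Gamma$, by \eqref{phys}. This gives $U_{\rm lin}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}(ii)]
When the speeds coincide, any solution $(n,v)$ of the isothermal Euler equations gives a solution of \eqref{EP} with $n_a=n$, $v_a=v$ and $\phi=0$. By uniqueness it suffices to make such a solution blow up. We use a variant of the argument of \cite{Sid}.

Rescale the sound speed to $1$. Take $n(0)=1+\ep\chi$ and $v(0)=-2\ep\nabla\chi$, where $0\le\chi\not\equiv0$ is smooth and supported in the unit disc. Suppose the solution is global. It equals $(1,0)$ for $|x|\ge1+t$. The function $F=\int(n-1)e^{x_1}dx$ satisfies $F'=\int nv_1e^{x_1}dx$, and by Cauchy--Schwarz
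\[
F''-F=\int nv_1^2e^{x_1}dx\ge\frac{(F')^2}{F+Ce^t(1+t)^{1/2}} .
\]
Put $f=e^{-t}F$. For small $\ep$ we have $f(0)>0$ and $f'(0)>0$. It follows that $f'>0$ and
\[
f''+2f'\gtrsim_\ep(1+t)^{-1/2}f .
\]
So $f\gtrsim t^k$ for large $t$ implies $f\gtrsim t^{k+1/2}$, and $f$ grows faster than every power of $t$. But conservation of mass gives $f\lesssim\int_{|x|\le1+t}n\,dx\lesssim(1+t)^2$, a contradiction.
\end{proof}

\end{document}
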